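\documentclass[12pt, a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\level}{level}
\DeclareMathOperator{\ul}{ul}
\DeclareMathOperator{\MF}{MF}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
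\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{\large\bf Boundedness theorems for Orlov spectra of commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ultimate level of an object of a triangulated category is defined as the
supremum of its finite levels with respect to all objects. Two theorems on the
generation of derived categories and singularity categories of commutative
rings are proved. The boundedness theorem states that every object of the
bounded derived category of a complete intersection has finite ultimate level,
whatever the codimension and the singular locus are. So the derived category
and the singularity category have finite Orlov spectra, and Orlov's boundedness
question has a positive answer for affine local complete intersections, smooth
affine varieties included. The unboundedness theorem states that both spectra
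are infinite for a commutative algebra of length six, and for Gorenstein
isolated singularities of every Krull dimension.
\end{abstract}

\section{\large Introduction}

We fix an algebraically closed field $k$. Apart from group algebras, free
algebras and Yoneda algebras, our rings are commutative and noetherian. For a
ring $R$ we write $D^b(R)$ for the bounded derived category of finitely
generated modules, and $\Dsg(R)$ for the {\it singularity category}, its
Verdier quotient by the perfect complexes. The {\it generation time} of an
object $G$ of a triangulated category is the number of cones needed to build
all objects from $G$, when sums, summands and shifts are free. The finite
generation times form the {\it Orlov spectrum} of the category. Its least
element is the Rouquier dimension. About its supremum there are two basic
problems:

\medskip

{\bf Problem I.} {\it Is the Orlov spectrum of the bounded derived category of
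coherent sheaves on a smooth quasi-projective scheme bounded? What happens for
singular schemes?}

\medskip

{\bf Problem II.} {\it Is the Orlov spectrum of the singularity category of an
isolated singularity bounded?}

\medskip

\noindent Generation time goes back to Bondal and Van den Bergh \cite{BV03} and
Rouquier \cite{Ro08}. Problem I was posed by Orlov \cite{Or09}, who showed that
the spectrum is $\{1\}$ for a smooth affine curve and $\{1,2\}$ for the
projective line. For an elliptic curve it is $\{1,2,3,4\}$ \cite{BFK12}. We are
concerned with affine schemes, where, as far as we know, the answer was unknown
even for the plane. Problem II is the local counterpart of Problem I. It arises
from the theorem of Ballard, Favero and Katzarkov \cite{BFK12} that the answer
is positive for isolated hypersurface singularities in characteristic zero.
Takahashi \cite{Ta24} extended their theorem to the excellent equicharacteristic
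isolated singularities which are uniformly dominant, for instance Burch rings.

Both results on Problem II rest on the fact that every non-zero object of
$\Dsg(R)$ builds the residue field in a bounded number of steps. This is false
as soon as $\Dsg(R)$ has a non-zero thick subcategory not containing the residue
field, as it does for a complete intersection of codimension at least two. The
thick subcategories over a complete intersection were classified by Stevenson
\cite{St14}, following the classification of Hopkins and Neeman for perfect
complexes \cite{Ho87,Ne92}. These theorems decide whether $G$ builds $X$, but
they give no bound on the number of steps which is independent of $G$.

We shall obtain such a bound for complete intersections, and show that it does
not exist in general:

\medskip

{\bf Theorem I.} {\it Let $R$ be a complete intersection local ring, or a
locally complete intersection ring essentially of finite type over a field or
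over $\mathbb{Z}$. For each $X \in D^b(R)$ there is a number $N$ such that every
object which builds $X$ does so in at most $N$ steps. The Orlov spectra of
$D^b(R)$ and $\Dsg(R)$ are finite.}

\medskip

{\bf Theorem II.} {\it The Orlov spectra of $D^b(R)$ and $\Dsg(R)$ are infinite
for $R = k[x,y,t]/(x^2,xy,y^2,t^2)$. For every $d \geq 0$ they are infinite for
some Gorenstein isolated singularity $R$ of dimension $d$, essentially of finite
type over $k$.}

\medskip

Thus Problem II has a negative answer, even for Gorenstein rings, while the
finiteness theorem of Ballard, Favero and Katzarkov holds in every codimension
and characteristic, and for non-isolated singularities. For affine schemes, the
answer to Problem I is positive in the smooth case and negative in the singular
case, already in dimension zero.

Our theorems are in the spirit of the work of Zhang and Han on Brauer-Thrall type
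theorems for derived categories \cite{ZH16}. They control a complex through its
cohomology along the triangles which build it, establish unboundedness for an
explicit test algebra, and carry it to other algebras by cleaving functors, that
is, by adjunctions which split. We study boundedness for generators in place of
indecomposable objects, and splittings also occur in our proofs, although no theorem of \cite{ZH16} is needed. For
Theorem I the splitting comes from birational modifications of regular schemes.
For Theorem II the cohomology takes values in modules over a free algebra, and
the splittings come from algebra retracts and deformations. Borrowed ideas
are credited where they occur.

Section 2 introduces the ultimate level, proves a uniform tensor nilpotence
theorem and applies it to matrix factorizations. This gives Theorem I, an
explicit bound for regular rings, and the finiteness of the Orlov spectra of
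finite $p$-groups. Section 3 constructs a chain of modules over a free algebra,
turns it into slow generators over the algebra of length six, and transfers them
to isolated singularities. This gives Theorem II.

\section{\large The boundedness theorem}

\subsection{\normalsize Levels and Orlov spectra}

Let $\cT$ be a triangulated category. For classes of objects $\mathcal{X}$ and
$\mathcal{Y}$, let $\mathcal{X} * \mathcal{Y}$ consist of the objects $E$
admitting a triangle $X \to E \to Y \to X[1]$ with $X \in \mathcal{X}$ and
$Y \in \mathcal{Y}$. This operation is associative. For $G \in \cT$, let
$\mathcal{G}$ be the class of finite direct sums of shifts of $G$, and
$\langle G \rangle_n$ the class of direct summands of objects in the $n$-fold
product $\mathcal{G} * \cdots * \mathcal{G}$, with $\langle G \rangle_0 = 0$.
The union of these classes is the thick subcategory $\thick(G)$ generated by
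$G$.

\begin{definition}
The {\it level} \cite{ABIM10} of $X$ with respect to $G$ is
$$\level_G(X) := \inf\{n \mid X \in \langle G \rangle_n\}.$$
We call $G$ a {\it generator} if $\thick(G) = \cT$, and a {\it strong generator}
if $\langle G \rangle_{n+1} = \cT$ for some $n \geq 0$. The least such $n$ is
the {\it generation time} of $G$. The {\it Orlov spectrum} of $\cT$ is the set
of generation times of its strong generators.
\end{definition}

Triangle functors do not increase levels, and
$\level_G(X) \leq \level_G(H) \cdot \level_H(X)$ when the two factors are
finite. So all generators are strong if one of them is. The octahedral axiom
gives the following fact.

\medskip

$(*)$ {\it If the composition of morphisms $X_0 \to X_1 \to \cdots \to X_m$ is
zero and all their cones lie in $\langle G \rangle_l$, then
$X_0 \in \langle G \rangle_{ml}$.}

\medskip

\noindent A morphism $g$ is a {\it $G$-ghost} if $\Hom(G[i],g) = 0$ for all $i$.
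The ghost lemma says that a composition of $n$ such morphisms is zero if its
source lies in $\langle G \rangle_n$ (see \cite[Section 2]{BFK12}).

\begin{definition}
The {\it ultimate level} of $X \in \cT$ is
$$\ul(X) := \sup\{\level_G(X) \mid G \in \cT, \ X \in \thick(G)\}.$$
We call $\cT$ {\it level bounded} if $\ul(X) < \infty$ for all $X \in \cT$.
\end{definition}

\begin{proposition} \label{prop-formal}
If $\cT$ is level bounded, then its Orlov spectrum is finite, and its thick
subcategories and Verdier quotients are level bounded.
\end{proposition}

\begin{proof}
If the spectrum is not empty, fix $H$ and $n$ with
$\cT = \langle H \rangle_n$. Every generator $G$ satisfies
$\cT = \langle G \rangle_{n \cdot \ul(H)}$. The assertion on thick subcategories
is clear. If $X \in \thick(G)$ in $\cT/\cK$, then $X$ lies in the thick
subcategory of $\cT$ generated by $G$ and $\cK$, hence in $\thick(G \oplus K)$
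for some $K \in \cK$. So the level of $X$ with respect to $G$ in $\cT/\cK$ is at
most the ultimate level of $X$ in $\cT$.
\end{proof}

\subsection{\normalsize Uniform tensor nilpotence}

The theorem of Hopkins and Neeman is proved by showing that a certain morphism
has a vanishing tensor power. We need an exponent which does not depend on the
morphism. In this subsection, complexes may be unbounded and have quasi-coherent
cohomology, and tensor products and pull-backs are derived. The pull-back of a
morphism $\eta$ to a scheme $Y$ is written $\eta_Y$. Three known theorems are
used.

\medskip

(A) (Bhatt \cite[Theorem 1.2]{Bh18}) If $U$ is a regular noetherian affine
scheme and $\pi : Y \to U$ is proper and surjective, then
$\cO_U \to \mathbf{R}\pi_*\cO_Y$ is a split monomorphism in the derived
category.

\smallskip

(B) (Gabber \cite[Exp.~VII, Theorem 1.1 and Exp.~II, Theorem 3.2.1]{ILO14}) For
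an excellent noetherian integral scheme $Z$, there are a proper surjective
morphism $V \to Z$ and a finite open cover $V = \bigcup_j V_j$ such that each
$V_j \to Z$ factors through a regular integral affine scheme of finite type over
$Z$. For varieties this follows from de Jong's alterations \cite{dJ96}.

\smallskip

(C) (Hopkins \cite{Ho87}, Neeman \cite{Ne92}) If $K$ and $L$ are perfect
complexes over a ring and the support of $K$ is contained in that of $L$, then
$K \in \thick(L)$.

\medskip

Theorem (B) was applied to strong generation by Aoki \cite{Ao21}. A closely
related use of derived splittings and alterations occurs in the proof of the
uniform Brian\c{c}on-Skoda theorem by Ma, McDonald, R.G. and Schwede
\cite{MMRS25}.

\begin{lemma} \label{lem-cover}
Let $Y = Y_1 \cup \cdots \cup Y_r$ be an open cover of a noetherian scheme, and
$\eta : \cO_Y \to J$ a morphism in its derived category which vanishes on each
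$Y_i$. Then $\eta^{\otimes r} = 0$.
\end{lemma}

\begin{proof}
Let $u_i : Y_i \to Y$ be the inclusion, and form a triangle
$J_i \to J \to \mathbf{R}u_{i*}u_i^*J \to J_i[1]$. By adjunction $\eta$ factors
through $J_i$. So $\eta^{\otimes r}$ factors through
$J_1 \otimes \cdots \otimes J_r$, which is zero because $J_i$ vanishes on $Y_i$.
\end{proof}

\begin{definition}
Let $U$ be a noetherian integral affine scheme. A morphism
$\eta : \cO_U \to J$ is {\it birationally null} if there is a projective
birational morphism $Y \to U$, with $Y$ integral, such that $\eta_Y$ vanishes on
every affine open subset of $Y$.

Let $S$ be a ring and $Z \subseteq \Spec S$ a closed subset. A morphism
$\eta : S \to J$ is {\it birationally null along $Z$} if $\eta_U$ is
birationally null for every integral affine scheme $U$ of finite type over $S$
with image in $Z$.
\end{definition}

\begin{lemma} \label{lem-regular}
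Let $U$ be a regular integral affine scheme of finite dimension $e$. If
$\eta : \cO_U \to J$ is birationally null, then $\eta^{\otimes (e+1)} = 0$.
\end{lemma}

\begin{proof}
Take $\pi : Y \to U$ as in the definition. Then $\dim Y \leq e$. By prime
avoidance in a homogeneous coordinate ring of $Y$, choose forms
$s_0, \ldots, s_e$ of positive degree such that $s_i$ vanishes on no irreducible
component of the common zero set of $s_0, \ldots, s_{i-1}$. They have no common
zero, so $Y$ is covered by $e+1$ affine open subsets. Lemma~\ref{lem-cover}
gives $\eta_Y^{\otimes(e+1)} = 0$. By the projection formula,
$\eta^{\otimes(e+1)} \otimes \mathbf{R}\pi_*\cO_Y = 0$. Now apply (A).
\end{proof}

\begin{proposition} \label{prop-nil}
Let $S$ be an excellent regular ring of finite Krull dimension, and $K$ a
perfect complex with support $Z$. There is $m \geq 1$ such that
$\eta^{\otimes m} \otimes K = 0$ for every morphism $\eta : S \to J$ which is
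birationally null along $Z$.
\end{proposition}

\begin{proof}
Keep $Z$ fixed. Let $\mathcal{N}$ be the class of perfect complexes $L$ for
which there is $m$ with $\eta^{\otimes m} \otimes L = 0$ for all these $\eta$.
It is closed under shifts and summands. Let $L' \to L \to L'' \to L'[1]$ be a
triangle with $\eta^{\otimes a} \otimes L'' = 0$ and
$\eta^{\otimes b} \otimes L' = 0$. Then $\eta^{\otimes a} \otimes L$ factors
through $J^{\otimes a} \otimes L'$, and so
$\eta^{\otimes (a+b)} \otimes L = 0$. Hence $\mathcal{N}$ is thick.

Let $Z'$ be an irreducible component of $Z$, with its reduced structure. Apply
(B) to $Z'$. We get a proper morphism $g : V \to \Spec S$ with image $Z'$, a
cover $V = V_1 \cup \cdots \cup V_r$, and factorizations $V_j \to U_j \to Z'$
with $U_j$ regular, integral and affine. Put $e = \max_j \dim U_j$. These data
do not depend on $\eta$. By Lemma~\ref{lem-regular}, $\eta^{\otimes(e+1)}$
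vanishes on each $U_j$, hence on each $V_j$. By Lemma~\ref{lem-cover},
$\eta_V^{\otimes r(e+1)} = 0$. The complex $\mathbf{R}g_*\cO_V$ is perfect since
$g$ is proper and $S$ is regular, and it lies in $\mathcal{N}$ by the projection
formula. Its support is $Z'$. Summing over all components and applying (C), we
obtain $K \in \mathcal{N}$.
\end{proof}

\subsection{\normalsize Matrix factorizations}

Let $S$ be a regular ring of finite Krull dimension and $W \in S$. A {\it matrix
factorization} of $W$ is a finitely generated projective $\mathbb{Z}/2$-graded
$S$-module with an odd endomorphism $\partial$ such that $\partial^2 = W$. Their
homotopy category $\MF(S,W)$ is triangulated. The tensor product over $S$ takes
$\MF(S,W) \times \MF(S,W')$ to $\MF(S,W+W')$ and is exact in each variable. The
dual $G^\vee = \Hom_S(G,S)$ of $G \in \MF(S,W)$ lies in $\MF(S,-W)$.

An object $E \in \MF(S,0)$ unfolds to a $2$-periodic $\mathbb{Z}$-graded complex
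$\widetilde{E}$. As $S$ has finite global dimension, exact complexes of
projective modules are contractible. Therefore all complexes of projective
modules are homotopically projective, and their derived tensor products and
pull-backs are computed termwise.

\begin{lemma} \label{lem-periodic}
$\MF(S,0) = \langle S \rangle_{\dim S + 1}$.
\end{lemma}

\begin{proof}
Starting from any $E_0$, form triangles $P_i \to E_i \to E_{i+1} \to P_i[1]$,
where $P_i$ is finite free with zero differential and $P_i \to E_i$ is
surjective on homology. The homology of $E_{i+1}$ is a shifted syzygy of that of
$E_i$. For $i = \dim S$ the homology of $E_i$ is projective, so $E_i$ is
homotopy equivalent to it and lies in $\langle S \rangle_1$.
\end{proof}

For $G \in \MF(S,W)$, complete the evaluation map to a triangle in $\MF(S,0)$:
\begin{equation} \label{eq-eta}
G^\vee \otimes G \longrightarrow S \stackrel{\eta}{\longrightarrow} J
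\longrightarrow (G^\vee \otimes G)[1].
\end{equation}
The cycle $\eta(1)$ also defines a chain map
$\widetilde{\eta} : S \to \widetilde{J}$, with $S$ placed in degree zero.

\begin{lemma} \label{lem-null}
Let $Z \subseteq \Spec S$ be a closed subset on which $W$ vanishes. If the
periodic complex $G \otimes \kappa(\fp)$ has non-zero homology for every
$\fp \in Z$, then $\widetilde{\eta}$ is birationally null along $Z$.
\end{lemma}

\begin{proof}
Let $U$ be an integral affine scheme of finite type over $S$ with image in $Z$.
Then $W = 0$ on $U$, and the generic fibre of $G_U$ has non-zero homology in
some degree $i \in \mathbb{Z}/2$. Its boundaries and cycles in degree $i$ define
a rational section of a flag bundle of $G^i_U$. Let $Y$ be the closure of this
section with its reduced structure. It is integral, and it is projective and
birational over $U$. It carries subbundles
$\mathcal{B} \subset \mathcal{C} \subseteq G^i_Y$ with
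$\mathcal{C}/\mathcal{B}$ locally free of positive rank. We have
$\partial(G_Y^{i-1}) \subseteq \mathcal{B}$ and $\partial(\mathcal{C}) = 0$,
because this is true at the generic point.

Near any point of $Y$, choose a section $s$ of $\mathcal{C}$ and a linear form
$\varphi$ on $G_Y^i$ with $\varphi(\mathcal{B}) = 0$ and $\varphi(s) = 1$. Then
$\varphi \otimes s$ is an even cycle of $G_Y^\vee \otimes G_Y$ with evaluation
$1$. So $\eta(1)$ is locally a boundary in $J_Y$. By quasi-coherence it is a
boundary on every affine open subset.
\end{proof}

\begin{lemma} \label{lem-build}
Let $G, H \in \MF(S,W)$, and let $K$ be the Koszul complex on a finite, possibly
empty, sequence of elements of $S$ annihilating $\End_{\MF(S,W)}(H)$. If
$\widetilde{\eta}^{\otimes m} \otimes K = 0$ in the derived category of $S$,
then $\level_G(H) \leq m(\dim S + 1)$.
\end{lemma}

\begin{proof}
The chain map $K \to \widetilde{J}^{\otimes m} \otimes K$ is null homotopic.
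Compose it with the map induced by the canonical chain map from
$\widetilde{J}^{\otimes m}$ to the unfolding of $J^{\otimes m}$, and reduce the
grading of $K$ modulo $2$. We get $\eta^{\otimes m} \otimes K = 0$ in
$\MF(S,0)$. The elements defining $K$ act as zero on $H$, so $H$ is a direct
summand of $K \otimes H$. Hence the composition
$$H \to J \otimes H \to J^{\otimes 2} \otimes H \to \cdots \to
J^{\otimes m} \otimes H$$
is zero. By (\ref{eq-eta}), the cones of these morphisms are shifts of the
objects $G \otimes E_i$, where
$E_i = G^\vee \otimes J^{\otimes i} \otimes H \in \MF(S,0)$. They lie in
$\langle G \rangle_{\dim S + 1}$ by Lemma~\ref{lem-periodic}. Now apply $(*)$.
\end{proof}

\begin{proposition} \label{prop-mf}
If $S$ is an excellent regular ring of finite Krull dimension, then $\MF(S,W)$
is level bounded for every $W \in S$.
\end{proposition}

\begin{proof}
Fix $H$. Let $\mathfrak{a}$ be the annihilator of the finitely generated
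$S$-module $\End_{\MF(S,W)}(H)$, let $K$ be the Koszul complex on generators of
$\mathfrak{a}$, and let $Z = V(\mathfrak{a})$ be its support. The odd map which
is $\partial$ on $H^0$ and zero on $H^1$ is a null homotopy of
$W \cdot \mathrm{id}_H$, so $W \in \mathfrak{a}$.

Suppose that $H \otimes \kappa(\fp)$ is exact for some $\fp \in Z$. Lift a
contraction of it to an odd endomorphism $h$ of $H_\fp$. Then
$\partial h + h\partial$ is null homotopic, and it is invertible by Nakayama's
lemma. So $\End_{\MF(S,W)}(H)_\fp = 0$, contradicting
$\mathfrak{a} \subseteq \fp$.

Now let $H \in \thick(G)$. For $\fp \in Z$, the objects with exact fibre at
$\fp$ form a thick subcategory. It does not contain $H$, hence it does not
contain $G$. By Lemma~\ref{lem-null}, the morphism $\widetilde{\eta}$ attached
to $G$ is birationally null along $Z$. Let $m$ be the number given by
Proposition~\ref{prop-nil} for $K$, which is independent of $G$.
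Lemma~\ref{lem-build} gives $\ul(H) \leq m(\dim S + 1)$.
\end{proof}

Assume now that $S$ is $\mathbb{Z}$-graded and concentrated in even degrees, and
that $W$ has degree $2$. Let $\MF^{\rm gr}(S,W)$ be the homotopy category of
finitely generated graded projective $S$-modules with an endomorphism $\partial$
of degree $1$ such that $\partial^2 = W$. Separating even and odd degrees
identifies it with the usual category of graded matrix factorizations for the
halved grading of $S$. Reduction of degrees modulo $2$ is a triangle functor
$X \mapsto \overline{X}$ to $\MF(S,W)$.

\begin{lemma} \label{lem-graded}
$\level_G(X) = \level_{\overline{G}}(\overline{X})$ for all
$G, X \in \MF^{\rm gr}(S,W)$.
\end{lemma}

\begin{proof}
Decomposing homomorphisms into homogeneous components gives
\begin{equation} \label{eq-orbit}
\Hom(\overline{X}, \overline{Y}) = \bigoplus_{i \in \mathbb{Z}} \Hom(X, Y[2i]).
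\end{equation}
For any $Y$, the graded $S$-module $\bigoplus_i \Hom(G[-i],Y)$ is finitely
generated. A finite set of homogeneous generators gives a morphism $G' \to Y$,
with $G' \in \langle G \rangle_1$, through which every morphism $G[i] \to Y$
factors. So there are $G$-ghosts $X = X_0 \to X_1 \to X_2 \to \cdots$ with cones
in $\langle G \rangle_1$. By (\ref{eq-orbit}) their images are
$\overline{G}$-ghosts. If $\overline{X} \in \langle \overline{G} \rangle_n$,
then $\overline{X}_0 \to \overline{X}_n$ is zero by the ghost lemma. Thus
$X_0 \to X_n$ is zero by (\ref{eq-orbit}), and $X \in \langle G \rangle_n$ by
$(*)$. The other inequality holds for every triangle functor.
\end{proof}

\subsection{\normalsize The boundedness theorem}

Two further known results lead from matrix factorizations to complete
intersections.

\medskip

(D) (Burke and Stevenson \cite[Section 7]{BS15}) Let $Q$ be a regular ring of
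finite Krull dimension and $f_1, \ldots, f_c$ a regular sequence in $Q$. Put
$S = Q[\chi_1, \ldots, \chi_c]$ with $\deg \chi_i = 2$, and
$W = \sum_i f_i\chi_i$. There is a triangle equivalence
$D^b(Q/(f_1, \ldots, f_c)) \simeq \MF^{\rm gr}(S,W)$. For $c = 0$ this just says
that all objects of $D^b(Q)$ are perfect.

\smallskip

(E) (Letz \cite{Le21}) For $G, X \in D^b(R)$ one has
$\level_G(X) = \sup_{\fp} \level_{G_\fp}(X_\fp)$, where $\fp$ runs over
$\Spec R$. If $R$ is local, then $\level_G(X)$ is unchanged by base change to
the completion of $R$.

\medskip

The next result contains Theorem I.

\begin{theorem} \label{thm-bounded}
Let $R$ be a complete intersection local ring, or a locally complete
intersection ring essentially of finite type over a field or over $\mathbb{Z}$.
Then $D^b(R)$ is level bounded. Every Verdier quotient of a thick subcategory of
$D^b(R)$, in particular $D^b(R)$ and $\Dsg(R)$, has finite Orlov spectrum.
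\end{theorem}

\begin{proof}
First let $R'$ be the quotient of an excellent regular ring of finite Krull
dimension by a regular sequence. The ring $S$ in (D) is again excellent, regular
and of finite dimension. So $D^b(R')$ is level bounded by
Lemma~\ref{lem-graded} and Proposition~\ref{prop-mf}.

If $R$ is a complete intersection local ring, then its completion $\widehat{R}$
is of this form, and (E) gives
$\ul(X) \leq \ul(\widehat{R} \otimes_R X) < \infty$. In the other case write
$R = Q/I$, where $Q$ is a localization of a polynomial ring over the field or
over $\mathbb{Z}$. Near each point of $\Spec R$ the ideal $I$ is generated by a
regular sequence. So there are elements $a_1, \ldots, a_r$ generating the unit
ideal of $R$ such that each $R_{a_i}$ is of the above form, and (E) gives
$\ul(X) \leq \max_i \ul(X_{a_i}) < \infty$. The last assertion follows from
Proposition~\ref{prop-formal}.
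\end{proof}

When $R$ is excellent, the spectra of $D^b(R)$ and $\Dsg(R)$ are not empty
\cite{Ao21}. For regular rings the proof gives an explicit bound and does not
need excellence.

\begin{corollary}
Let $R$ be a regular ring of finite Krull dimension $d$. Every generator of
$D^b(R)$ has generation time at most $d^2 + 2d$.
\end{corollary}

\begin{proof}
We may assume that $R$ is a domain. Take $S = R$ and $W = 0$. No fibre of a
generator $G$ is exact, so $\widetilde{\eta}^{\otimes(d+1)} = 0$ by
Lemmas~\ref{lem-null} and \ref{lem-regular}. Lemma~\ref{lem-build} with $K = R$
and Lemma~\ref{lem-graded} give $D^b(R) = \langle G \rangle_{(d+1)^2}$.
\end{proof}

\begin{corollary}
Let $k$ have characteristic $p > 0$ and let $P$ be a finite $p$-group. Then
$D^b(kP)$ and the stable category of finite-dimensional $kP$-modules are level
bounded and have finite Orlov spectra.
\end{corollary}

\begin{proof}
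Let $E$ run over the elementary abelian subgroups of $P$. Carlson \cite{Ca00}
showed that $k$ is a direct summand of a finite-dimensional module filtered by
modules induced from these subgroups. So $k \in \thick(\bigoplus_E k[P/E])$,
with level $l$ say. Let $X \in \thick(G)$ in $D^b(kP)$. As $kE$ is a complete
intersection, the restriction of $X$ to $E$ has finite ultimate level $n_E$.
Inducing to $P$ gives
$X \otimes k[P/E] \in \langle G \otimes k[P/E] \rangle_{n_E}$. Moreover
$G \otimes k[P/E] \in \langle G \rangle_{|P|}$, because $k[P/E]$ is filtered by
trivial modules. Hence $\ul(X) \leq l \cdot |P| \cdot \max_E n_E$. The stable
category is a Verdier quotient of $D^b(kP)$, so Proposition~\ref{prop-formal}
completes the proof.
\end{proof}

\section{\large The unboundedness theorem}

\subsection{\normalsize A chain of modules over the free algebra}

Let $F = k\langle a,b \rangle$. We use right $F$-modules, and recall that
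submodules of free $F$-modules are free. For a module $M$, let $\sigma M$ be its
twist by the automorphism $a \mapsto -a$, $b \mapsto -b$. For $\lambda \in k$
put
$$B(\lambda) := F/(a-\lambda)F.$$
Then $\sigma B(\lambda) \cong B(-\lambda)$. As a $k[a]$-module, $B(\lambda)$ is
the direct sum of $k[a]/(a-\lambda)$ and the non-zero free module $bF$. The
spaces $\Hom_F(B(\mu),M)$ and $\Ext^1_F(B(\mu),M)$ are the kernel and the
cokernel of $a - \mu$ on $M$. Thus for all $\lambda, \mu \in k$,
\begin{equation} \label{eq-bricks}
\Hom_F(B(\mu),B(\lambda)) =
\begin{cases} k, & \mu = \lambda, \\ 0, & \mu \neq \lambda, \end{cases}
\qquad \Ext^1_F(B(\mu),B(\lambda)) \neq 0.
\end{equation}

Fix $\lambda_0 = 0, \lambda_1, \lambda_2, \ldots \in k$ with
$\lambda_i \neq \pm\lambda_j$ for $i \neq j$. Put $B_i := B(\lambda_i)$, and let
$Y_0 := F/(aF + bF)$, which is one-dimensional. There is an exact sequence
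\begin{equation} \label{eq-seed}
0 \longrightarrow F \longrightarrow B_0 \longrightarrow Y_0 \longrightarrow 0,
\end{equation}
in which the first map sends $1$ to $b$.

\begin{lemma} \label{lem-chain}
There are exact sequences of finitely presented $F$-modules
\begin{equation} \label{eq-chain}
0 \longrightarrow B_j \longrightarrow Y_j \longrightarrow Y_{j-1}
\longrightarrow 0 \qquad (j \geq 1)
\end{equation}
such that the following hold for all $j \geq 0$ and $\lambda \in k$:

{\rm (i)} $\Hom_F(B(\lambda),Y_j)$ is one-dimensional if $\lambda = \lambda_j$,
and zero otherwise;

{\rm (ii)} $\Hom_F(Y_j,B(\lambda)) = 0$;

{\rm (iii)} $\End_F(Y_j) = k$;

{\rm (iv)} every non-zero homomorphism $Y_j \to \sigma Y_j$ is bijective.
\end{lemma}

\begin{proof}
For $j = 0$, (i) and (iii) are clear, and (ii) holds because no non-zero element
of $B(\lambda)$ is killed by both $a$ and $b$.

Suppose that $Y_{j-1}$ is constructed, and let $u$ span
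$\Hom_F(B_{j-1},Y_{j-1})$. The map
$$u^* : \Ext^1_F(Y_{j-1},B_j) \longrightarrow \Ext^1_F(B_{j-1},B_j)$$
is surjective. For $j = 1$ this follows from (\ref{eq-seed}). For $j \geq 2$ it
holds because $u$ is injective and $F$ is hereditary. By (\ref{eq-bricks}) we
can choose an extension (\ref{eq-chain}) whose class is not in $\Ker u^*$. The
connecting maps
\begin{align*}
\Hom_F(B(\lambda),Y_{j-1}) &\longrightarrow \Ext^1_F(B(\lambda),B_j), \\
\Hom_F(B_j,B(\lambda)) &\longrightarrow \Ext^1_F(Y_{j-1},B(\lambda))
\end{align*}
are then injective for every $\lambda$. Hence
$\Hom_F(B(\lambda),Y_j) = \Hom_F(B(\lambda),B_j)$ and
$\Hom_F(Y_j,B(\lambda)) = \Hom_F(Y_{j-1},B(\lambda))$, which gives (i) and (ii).
As $\Hom_F(Y_j,B_j) = 0 = \Hom_F(B_j,Y_{j-1})$, the space $\End_F(Y_j)$ embeds
into $\Hom_F(Y_j,Y_{j-1}) = \End_F(Y_{j-1})$. This gives (iii).

If $j = 0$ or $k$ has characteristic $2$, then $\sigma Y_j = Y_j$ and (iv)
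follows from (iii). Otherwise $-\lambda_i \neq \lambda_j$ for all $i$, so
$\Hom_F(B_i,\sigma Y_j) = 0$ for all $i$ by (i). Since $Y_j$ is filtered by
$B_j, \ldots, B_1$ and a quotient of $B_0$, we get
$\Hom_F(Y_j,\sigma Y_j) = 0$.
\end{proof}

For a set $\cS$ of modules, let $\Filt \cS$ be the class of modules having a
finite filtration with factors isomorphic to members of $\cS$. The next lemma is
a one-sided form of Ringel's simplification \cite[1.2]{Ri76}. Its case
$\cS = \cU$ is used in \cite{Pi25}, following de Jong, to show that certain
objects are not generators.

\begin{lemma} \label{lem-filt}
Let $\cS \subseteq \cU$ be sets of modules such that every non-zero homomorphism
from a member of $\cS$ to a member of $\cU$ is bijective. Let $f : M \to N$ be a
homomorphism with $M \in \Filt \cS$ and $N \in \Filt \cU$. Then
$\Ker f, \Img f \in \Filt \cS$ and $\Coker f \in \Filt \cU$.
\end{lemma}

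\begin{proof}
First let $M \in \cS$ and $f \neq 0$. Let $N_i$ be the first term of a
filtration of $N$ which contains $f(M)$. The map $M \to N_i/N_{i-1}$ is
bijective. So $f$ is injective, $N_i = N_{i-1} \oplus f(M)$, and $\Coker f$ is
filtered by the remaining factors of $N$.

In general we use induction on the length of a filtration of $M$, with first
term $M' \in \cS$. If $f(M') = 0$, then the induced map $M/M' \to N$ has the
same image and cokernel as $f$, and its kernel is $(\Ker f)/M'$. Otherwise $f$
is injective on $M'$ and $N/f(M') \in \Filt \cU$. The induced map
$M/M' \to N/f(M')$ has the same kernel and cokernel as $f$, and its image is
$(\Img f)/f(M')$.
\end{proof}

Fix $n \geq 1$. For $0 \leq j \leq n$ put
\begin{align*}
\cS_j &:= \{Y_j, \sigma Y_j\} \cup
\{B_i, \sigma B_i \mid 0 \leq i \leq n, \ i \neq j\}, \\
\cU_j &:= \{Y_j, \sigma Y_j\} \cup \{B_i, \sigma B_i \mid i \geq 0\},
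\end{align*}
and put $\mathcal{Z} := \{B_{n+1}, \sigma B_{n+1}\}$. By (\ref{eq-bricks}) and
Lemma~\ref{lem-chain}, Lemma~\ref{lem-filt} applies to $\cS_j \subseteq \cU_j$,
to $\cS_j \subseteq \cS_j$ and to $\mathcal{Z} \subseteq \mathcal{Z}$. So
$\Filt \cS_j$ and $\Filt \mathcal{Z}$ are closed under kernels, cokernels,
extensions, direct summands and $\sigma$. Moreover,
\begin{equation} \label{eq-filt}
\begin{gathered}
Y_n \in \Filt \cS_j, \qquad \Hom_F(\Filt \mathcal{Z}, \Filt \cS_j) = 0, \\
\Filt \cU_j \subseteq \Filt \cU_{j-1} \quad (j \geq 1).
\end{gathered}
\end{equation}

\begin{definition}
An {\it $F$-cohomology} on a triangulated category $\cT$ is a covariant
cohomological functor $\Phi : \cT \to \Mod F$ with a natural isomorphism
$\Phi(X[1]) \cong \sigma\Phi(X)$.
\end{definition}

For such a functor, the preimages of $\Filt \cS_j$ and $\Filt \mathcal{Z}$ are
thick subcategories of $\cT$. We write $\cK_j$ for the preimage of
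$\Filt \cS_j$.

\begin{proposition} \label{prop-lower}
Let $\Phi$ be an $F$-cohomology on $\cT$. Let $G$ be a finite direct sum of
objects each of which lies in all but at most one of $\cK_0, \ldots, \cK_n$. If
$0 \neq \Phi(Z) \in \Filt \mathcal{Z}$, then $\level_G(Z) > n$.
\end{proposition}

\begin{proof}
For $1 \leq j \leq n$, the object $G$ is the direct sum of an object of $\cK_j$
and an object of $\cK_{j-1}$. So the finite sums of shifts of $G$ lie in
$\cK_j * \cK_{j-1}$. Since $\cK_j * \cK_j = \cK_j$, every object of
$\langle G \rangle_n$ is a direct summand of an object of
$\cK_n * \cK_{n-1} * \cdots * \cK_0$.

We prove the following claim by induction on $j$. {\it If
$E \in \cK_j * \cdots * \cK_0$ and $\Phi(V) \in \Filt \cU_j$, then $\Phi$
annihilates every composition $Z \to E \to V$.} The case $j = n$ and $V = Z$
shows that $Z \notin \langle G \rangle_n$.

Take a triangle $E' \to E \to E'' \to E'[1]$ with $E' \in \cK_j$ and
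$E'' \in \cK_{j-1} * \cdots * \cK_0$, where $E'' = 0$ if $j = 0$. Let
$f : E' \to E \to V$ be the composition, and complete it to a triangle
$E' \to V \to V'' \to E'[1]$. There is an exact sequence
$$0 \longrightarrow \Coker \Phi(f) \longrightarrow \Phi(V'') \longrightarrow
\sigma \Ker \Phi(f) \longrightarrow 0,$$
so $\Phi(V'') \in \Filt \cU_j$ by Lemma~\ref{lem-filt}. The composition
$Z \to E \to V \to V''$ factors through $E''$. It is annihilated by $\Phi$,
trivially if $j = 0$, and by (\ref{eq-filt}) and the induction hypothesis if
$j \geq 1$. Thus $\Phi(Z) \to \Phi(V)$ takes values in $\Img \Phi(f)$. This
module lies in $\Filt \cS_j$ by Lemma~\ref{lem-filt}, so the map is zero by
(\ref{eq-filt}).
\end{proof}

\subsection{\normalsize An algebra of length six}

Put $A_0 := k[x,y]/(x,y)^2$, $D := k[t]/(t^2)$ and
$$\Lambda := A_0 \otimes_k D = k[x,y,t]/(x^2,xy,y^2,t^2).$$
The Yoneda algebras of $k$ over $A_0$ and $D$ are $k\langle\alpha,\beta\rangle$
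and $k[\tau]$, with generators of degree one. By the K\"unneth formula,
$$\Gamma := \Ext^*_\Lambda(k,k) = k\langle\alpha,\beta,\tau\rangle/
(\alpha\tau + \tau\alpha, \ \beta\tau + \tau\beta).$$
The element $\chi = \tau^2$ is central. The algebra $\Gamma[\chi^{-1}]$ has a
basis of elements $w\tau^i$, with $w$ a word in $\alpha,\beta$ and
$i \in \mathbb{Z}$. So its part of degree zero is the free algebra $F$ on
$a = \alpha\tau^{-1}$ and $b = \beta\tau^{-1}$. Conjugation by $\tau$ changes
the signs of $a$ and $b$.

For $X \in D^b(\Lambda)$, the sum $\bigoplus_i \Hom(k,X[i])$ is a graded right
$\Gamma$-module. We invert $\chi$ and take the part of degree zero:
$$\Phi(X) := \Big(\bigoplus_i \Hom(k,X[i])\Big)[\chi^{-1}]_0
= \varinjlim_{l} \Hom(k[-2l],X).$$
This is a cohomological functor to $\Mod F$, and right multiplication by $\tau$
gives $\Phi(X[1]) \cong \sigma\Phi(X)$. So $\Phi$ is an $F$-cohomology. We have
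$\Phi(k[-2l]) \cong F$, with the class of the identity as a basis. For a
finite-dimensional $A_0$-module $M$, the element $\tau$ acts as zero on
$\Ext^*_\Lambda(k,M \otimes_k D) = \Ext^*_{A_0}(k,M) \otimes_k \Hom_D(k,D)$.
Hence
\begin{equation} \label{eq-kill}
\Phi(M \otimes_k D) = 0.
\end{equation}

\begin{lemma} \label{lem-realize}
Let $M$ be a finitely presented $F$-module, $X \in D^b(\Lambda)$, and
$u : M \to \Phi(X)$ a homomorphism. There are a morphism $f : X' \to X$ and an
isomorphism $\Phi(X') \cong M$ which identifies $\Phi(f)$ with $u$.
\end{lemma}

\begin{proof}
Choose an exact sequence $0 \to F^r \to F^s \to M \to 0$. For large $l$, the
composition $F^s \to M \to \Phi(X)$ is induced by a morphism
$p : k[-2l]^s \to X$. For large $l'$, the map $F^r \to F^s$ is induced by a
morphism $q : k[-2l']^r \to k[-2l]^s$. As $\Phi(pq) = 0$, a power of $\chi$
kills $pq$. Increasing $l'$, we may assume that $pq = 0$. Let $X'$ be the cone
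of $q$, and $f$ a factorization of $p$ through $X'$. Both $\Phi(q)$ and
$\Phi(q[1])$ are injective, so $\Phi(X') = \Coker \Phi(q) = M$ and
$\Phi(f) = u$.
\end{proof}

In particular, taking $X = 0$, we can choose objects $\widehat{Y}_n$ and
$\widehat{B}_i$ of $D^b(\Lambda)$ with $\Phi(\widehat{Y}_n) \cong Y_n$ and
$\Phi(\widehat{B}_i) \cong B_i$.

\begin{proposition} \label{prop-generator}
For every $n \geq 1$ there is $N \in D^b(\Lambda)$ with $\Phi(N) = 0$ such that
$$G_n := N \oplus \widehat{Y}_n \oplus \widehat{B}_0 \oplus \cdots \oplus
\widehat{B}_n$$
is a generator of $D^b(\Lambda)$.
\end{proposition}

\begin{proof}
Let $\mathcal{C}$ be the thick subcategory generated by
$\widehat{Y}_n, \widehat{B}_0, \ldots, \widehat{B}_n$ and all objects killed by
$\Phi$. It suffices to show that $k \in \mathcal{C}$, because $k$ is a generator
and only finitely many objects are needed to build it.

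Let $\mathcal{W}$ be the class of finitely presented modules isomorphic to
$\Phi(X)$ for some $X \in \mathcal{C}$. Suppose that
$M = \Phi(X_1) \in \mathcal{W}$ with $X_1 \in \mathcal{C}$, and let
$u : M \to \Phi(X_2)$ be any homomorphism. Apply Lemma~\ref{lem-realize} to
$(\mathrm{id},u) : M \to \Phi(X_1 \oplus X_2)$. The cone of the resulting
morphism $X' \to X_1$ is killed by $\Phi$, so $X' \in \mathcal{C}$. Thus $u$ is
induced by a morphism $X' \to X_2$ with $X' \in \mathcal{C}$.

Taking cones, we draw two conclusions. First, $\mathcal{W}$ contains the
cokernels of injections and the kernels of surjections between its members.
Second, $\Phi(X_2) \in \mathcal{W}$ implies $X_2 \in \mathcal{C}$. By
(\ref{eq-chain}), the modules $Y_{n-1}, \ldots, Y_0$ lie in $\mathcal{W}$. By
(\ref{eq-seed}), so does $F = \Phi(k)$. Hence $k \in \mathcal{C}$.
\end{proof}

\subsection{\normalsize Deformations}

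To pass from artinian rings to rings of positive dimension, we use an adjunction
which splits on the residue field.

\begin{lemma} \label{lem-deform}
Let $(R,\fm)$ be a local $k$-algebra with residue field $k$. Let
$z_1, \ldots, z_d \in \fm$ be a regular sequence which is linearly independent
modulo $\fm^2$, and put $\overline{R} = R/(z_1, \ldots, z_d)$. For
$X \in D^b(\overline{R})$, let
$\varepsilon_X : \overline{R} \otimes^L_R X \to X$ be the counit. Then, in
$D^b(\overline{R})$,

{\rm (i)} $\overline{R} \otimes^L_R X \in \thick(X)$ for all $X$;

{\rm (ii)} $\varepsilon_k$ is a split epimorphism.
\end{lemma}

\begin{proof}
Both properties are preserved under composition of quotient maps, so we may
assume that $d = 1$. The complex of bimodules
$\overline{R} \otimes^L_R \overline{R}$ has cohomology $\overline{R}$ in degrees
$-1$ and $0$, and no other cohomology. This yields triangles
$$X[1] \longrightarrow \overline{R} \otimes^L_R X
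\stackrel{\varepsilon_X}{\longrightarrow} X
\stackrel{\theta_X}{\longrightarrow} X[2],$$
which prove (i). Take $X = k$ and apply $\Hom(-,k[1])$. By adjunction we get an
exact sequence
$$0 \to \Ext^1_{\overline{R}}(k,k) \to \Ext^1_R(k,k) \to k \to
\Ext^2_{\overline{R}}(k,k),$$
whose last map sends $1$ to $\pm\theta_k$. The dimensions of the first two terms
are the embedding dimensions of $\overline{R}$ and $R$. They differ by one
because $z_1 \notin \fm^2$. Hence $\theta_k = 0$, which proves (ii).
\end{proof}

\subsection{\normalsize The unboundedness theorem}

A local ring is an {\it isolated singularity} if its localizations at
non-maximal primes are regular. This includes artinian local rings. We need the
following known facts.

\medskip

(F) Let $R$ be an isolated singularity essentially of finite type over $k$, with
residue field $k$. Then $R \oplus k$ is a generator of $D^b(R)$
\cite{Sc03,Ta14}. Moreover $D^b(R)$ has a strong generator, since this holds for
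finitely generated $k$-algebras \cite{Ro08} and passes to localizations.

\medskip

We say that a finite-dimensional commutative local $k$-algebra
$(A,\mathfrak{n})$ {\it contains a null plane} if there are
$x,y \in \mathfrak{n}$, linearly independent modulo $\mathfrak{n}^2$, with
$x^2 = xy = y^2 = 0$.

\begin{theorem} \label{thm-unbounded}
Let $(R,\fm)$ be an isolated singularity essentially of finite type over $k$.
Assume that there is a regular sequence $z_1, \ldots, z_d \in \fm$, linearly
independent modulo $\fm^2$, with an isomorphism of $k$-algebras
$$R/(z_1, \ldots, z_d) \cong A[t]/(t^2),$$
where $A$ contains a null plane. Then the Orlov spectra of $D^b(R)$ and
$\Dsg(R)$ are infinite.
\end{theorem}

\begin{proof}
The null plane gives a homomorphism $A_0 \to A$. It has a retraction, which
factors through $A/\mathfrak{n}^2$. So there are homomorphisms
$\Lambda \to \overline{R} \to \Lambda$ with composition the identity, where
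$\overline{R} = A \otimes_k D$. Let $\rho : D^b(\overline{R}) \to D^b(\Lambda)$
be the restriction along the first of them, and $\Psi : D^b(\Lambda) \to D^b(R)$
the restriction along $R \to \overline{R} \to \Lambda$. As $\overline{R}$ is
perfect over $R$, the formula
$$\Phi_R(X) := \Phi(\rho(\overline{R} \otimes^L_R X))$$
defines an $F$-cohomology on $D^b(R)$. By (\ref{eq-kill}) it kills $R$, so it
induces an $F$-cohomology on $\Dsg(R)$.

For $X \in D^b(\Lambda)$ put
$\Theta X := \rho(\overline{R} \otimes^L_R \Psi X)$, so that
$\Phi_R(\Psi X) = \Phi(\Theta X)$. By Lemma~\ref{lem-deform} we have
$\Theta X \in \thick(X)$, and there is a natural morphism $\Theta X \to X$ which
is a split epimorphism for $X = k$.

Fix $n \geq 1$. If $\Phi(X)$ lies in $\Filt \cS_j$ or in $\Filt \mathcal{Z}$,
then so does $\Phi_R(\Psi X)$, because $\Theta X \in \thick(X)$. Let $G_n$ be as
in Proposition~\ref{prop-generator}, and form the subcategories $\cK_j$ of
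$\Dsg(R)$ by means of $\Phi_R$. The objects $\Psi N$ and $\Psi\widehat{Y}_n$ lie
in every $\cK_j$, by (\ref{eq-filt}), and $\Psi\widehat{B}_i$ lies in $\cK_j$
for $j \neq i$. So $\Psi G_n$ satisfies the hypothesis of
Proposition~\ref{prop-lower}.

Let $Z \in D^b(\Lambda)$ be the cone of
$\alpha - \lambda_{n+1}\tau : k[-1] \to k$. Under $\Phi$ this morphism becomes
left multiplication by $a - \lambda_{n+1}$ on $F$. Hence
$\Phi(Z) \cong B_{n+1}$ and $\Phi(k) \to \Phi(Z)$ is surjective. By naturality,
the surjection $\Phi(\Theta k) \to \Phi(k) \to \Phi(Z)$ factors through
$\Phi(\Theta Z)$. Therefore $0 \neq \Phi_R(\Psi Z) \in \Filt \mathcal{Z}$, and
Proposition~\ref{prop-lower} gives
$$\level_{\Psi G_n}(\Psi Z) > n \quad \mbox{in } \Dsg(R).$$

On the other hand, $k = \Psi k \in \thick(\Psi G_n)$. By (F), the object
$R \oplus \Psi G_n$ is a strong generator of $D^b(R)$, and hence of $\Dsg(R)$.
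Its generation time is finite and at least $n$ in both categories. As $n$ is
arbitrary, both spectra are infinite.
\end{proof}

The case $d = 0$ and $A = A_0$ is the first assertion of Theorem II. The second
assertion is the following.

\begin{corollary}
For every $d \geq 0$ there is a Gorenstein isolated singularity $R$ of dimension
$d$, essentially of finite type over $k$, such that $D^b(R)$ and $\Dsg(R)$ have
infinite Orlov spectra.
\end{corollary}

\begin{proof}
We first find a standard graded Gorenstein algebra $C$ of dimension $d$, with
$\Proj C$ smooth, and a system of parameters $z_1, \ldots, z_d \in C_1$ such
that $A = C/(z_1, \ldots, z_d)$ contains a null plane.

For $d \geq 3$, let $C$ be the $d$-th Veronese subring of $k[u_1, \ldots, u_d]$.
It is the anticanonical ring of $\mathbb{P}^{d-1}$ and is Gorenstein. Take
$z_i = u_i^d$. The elements $x = u_1^{d-1}u_2$ and $y = u_1^{d-1}u_3$ span a
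null plane, since $x^2$, $xy$ and $y^2$ are divisible by $z_1$ in $C$.

For $d \leq 2$, start from the coordinate ring of the Segre variety
$\mathbb{P}^2 \times \mathbb{P}^2 \subset \mathbb{P}^8$. It is Gorenstein of
dimension $5$, with $h$-vector $(1,4,1)$. Let $C$ be its quotient by $5-d$
general linear forms, and take any linear system of parameters. Then
$\dim A_1 = 4$ and $\dim A_2 = 1$. As $k$ is algebraically closed, there is
$0 \neq x \in A_1$ with $x^2 = 0$. The space $\{y \in A_1 \mid xy = 0\}/kx$ has
dimension at least two, so it contains a non-zero class with $y^2 = 0$.

Now let $f$ be a general element of the space of quadrics
$$k\,t^2 + z_1C[t]_1 + \cdots + z_dC[t]_1 \subseteq C[t]_2,$$
where $\deg t = 1$. The scheme $\Proj C[t]$ is smooth outside its vertex. At any
closed point $p$ other than the vertex some $z_i$ does not vanish, so these
quadrics span $\cO_p/\fm_p^2$. By the usual proof of Bertini's theorem, the
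hypersurface $f = 0$ is smooth outside the vertex. It misses the vertex, because
the coefficient of $t^2$ in $f$ is not zero. Hence the localization $R$ of
$C[t]/(f)$ at its irrelevant ideal is an isolated singularity.

Up to a scalar, $f$ is monic in $t$. So $R$ is Gorenstein of dimension $d$, and
$z_1, \ldots, z_d$ is a regular sequence in $R$. This sequence is linearly
independent modulo $\fm^2$, and $R/(z_1, \ldots, z_d) = A[t]/(t^2)$.
Theorem~\ref{thm-unbounded} applies.
\end{proof}

The two theorems do not determine all rings with finite Orlov spectrum, but they
suggest a dichotomy. Let $(A,\mathfrak{n})$ be a finite-dimensional commutative
local $k$-algebra. If $A$ is a complete intersection, then $\Dsg(A[t]/(t^2))$
has finite Orlov spectrum by Theorem~\ref{thm-bounded}. If $\mathfrak{n}^2 = 0$,
then the converse holds by Theorem~\ref{thm-unbounded}. We do not know whether
it holds in general.

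\begin{question}
Must $A$ be a complete intersection if the Orlov spectrum of
$\Dsg(A[t]/(t^2))$ is finite?
\end{question}

\end{document}
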